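\documentclass{article}
\usepackage{amssymb, amsmath, amsthm, a4wide, hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adeg}{\widehat{\deg}\,}
\begin{document}
\title{Logarithmic equidistribution on CM abelian varieties\\ and Ih's Conjecture up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract:} Ih conjectured that the torsion points of an abelian variety which are $S$-integral with respect to an effective divisor $D$ are not Zariski dense, unless $D$ is a sum of torsion cosets. We prove this up to isogeny for every abelian variety with complex multiplication and every $D$: the conjecture holds for the image of $D$ under multiplication by any sufficiently large integer. The proof rests on an archimedean Galois equidistribution theorem for N\'eron functions, with a power saving, in which only a bounded number of conjugates is left out.

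\section{Introduction}
Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K\subseteq\C$. Let $\End(A)$ be its ring of geometric endomorphisms and fix a norm $|\cdot|$ on $\End(A)\otimes\mathbb R$. For a torsion point $\zeta$ we put
$$\delta(\zeta)=\min\{|\alpha|:\alpha\in\End(A)\setminus\{0\}\text{ with }\alpha(\zeta)=0\}$$
and we write $O(\zeta)$ for the Galois orbit of $\zeta$ over $K$. By a torsion coset we mean an abelian subvariety translated by a torsion point. Raynaud's theorem \cite{Ray} says that a set of torsion points is Zariski dense if and only if $\delta$ is unbounded on it.

On $\mathbb G_m^n$, Dimitrov and Habegger \cite{DH} proved that the mean of $\log|P|$ over the Galois orbit of a sufficiently generic torsion point is close to the Mahler measure of $P$, provided that the polynomial $P$ is essentially atoral. Schefer \cite{Sch} proved the $p$-adic counterpart and deduced Ih's Conjecture for divisors of $\mathbb G_m^n$ all of whose conjugates are essentially atoral. Both proofs restrict $P$ to subgroups of dimension one, which an abelian variety need not have.

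On $A$ the role of $-\log|P|$ is played by the N\'eron function $\lambda_Y$ of a divisor $Y$, see Section \ref{sec:notation}. For $g=1$ the corresponding equidistribution theorem is due to Baker, Ih and Rumely \cite{BIR}. In higher dimension, de Jong, Looper and Shokrieh \cite{JLS} treat function fields. Over number fields, de Jong, Laga and Shokrieh \cite{JLaS} average over all torsion points rather than over one orbit, and settle that question at the infinite places in various cases.

We consider Galois orbits when $A$ has complex multiplication, that is, when $A$ is geometrically isogenous to a product of simple CM abelian varieties. By \cite{ST} the following then holds after a finite extension of $K$.
\begin{itemize}
\item[$(*)$] $A$ has complex multiplication, all its endomorphisms are defined over $K$, and it has good reduction at every finite place of $K$.
\end{itemize}
Let $\mu$ be the Haar probability measure on $A(\C)$ and let $A^c,Y^c$ be the complex conjugates of $A,Y$. We call $Y$ \emph{real up to isogeny} if there are isogenies $\varphi:A\to B$ and $\varphi':A^c\to B$ with $\varphi(Y)=\varphi'(Y^c)$.

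\begin{theorem}\label{thm:arch}
Suppose that $A$ satisfies $(*)$ and $g\ge2$. Let $Y$ be an ample and geometrically irreducible divisor defined over $K$. There are $\kappa>0$ and $M\ge0$ such that for every torsion point $\zeta$ with $\delta(\zeta)$ large enough there is a set $\mathcal B\subseteq O(\zeta)$ of at most $M$ elements with
$$\frac1{[K(\zeta):K]}\sum_{\xi\in O(\zeta)\setminus\mathcal B}\lambda_Y(\xi)=\int_{A(\C)}\lambda_Y\,d\mu+O(\delta(\zeta)^{-\kappa}).$$
If $Y$ is not real up to isogeny and $K(\zeta)$ is stable under complex conjugation, one can take $\mathcal B=\emptyset$.
\end{theorem}

The last sentence is the analogue of the theorem of Dimitrov and Habegger. The condition on $Y$ replaces atorality, and the condition on $K(\zeta)$ is automatic for cyclotomic fields. At a finite place no conjugate has to be removed, and we get the analogue of Schefer's theorem.

\begin{theorem}\label{thm:padic}
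Suppose that $A$ satisfies $(*)$. Let $Y$ be a geometrically irreducible divisor defined over $K$ and let $p$ be a prime. There is $\kappa>0$ such that for every torsion point $\zeta$ with $\delta(\zeta)$ large enough
$$0\le\frac1{[K(\zeta):K]}\sum_{\sigma:K(\zeta)\to\C_p}\lambda_{Y,\sigma}(\zeta)\ll\delta(\zeta)^{-\kappa}.$$
\end{theorem}

Only the rate is new here. The convergence follows from Scanlon's theorem \cite{Sca} and Chambert-Loir's equidistribution theorem \cite{CL}.\\

Our main result is an application to Ih's Conjecture \cite{BIR}. Fix a projective model of $A$ over the ring of integers $\Z_K$. Let $S$ be a finite set of rational primes and $D$ an effective divisor on $A_{\overline\Q}$. A point of $A(\overline\Q)$ is \emph{$S$-integral with respect to $D$} if, over the ring of all algebraic integers, its closure meets the closure of $D$ only above $S$. The conjecture states that the $S$-integral torsion points are not Zariski dense if some component of $D$ is not a torsion coset. It is a theorem for $g=1$ \cite{BIR} and open in general.

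\begin{theorem}\label{thm:Ih}
Let $A$ be an abelian variety with complex multiplication over a number field. Let $D$ be an effective divisor on $A_{\overline\Q}$ with a component that is not a torsion coset. There is $m_0=m_0(A,D)$ such that for every integer $m\ge m_0$ and every finite set of primes $S$, the torsion points which are $S$-integral with respect to $[m](D)$ are not Zariski dense in $A$.
\end{theorem}

So Ih's Conjecture holds for $[m](D)$. Equivalently, the cosets $\xi+A[m]$ that consist of torsion points which are $S$-integral with respect to $D$ are not Zariski dense. There is no atorality hypothesis, $A$ need not be simple, and the torsion points are unrestricted. If $D$ is irreducible with trivial stabiliser, then $[m](D)$ is irreducible and birational to $D$.

We do not obtain $m_0=1$. That would follow if one could always take $\mathcal B=\emptyset$ in Theorem \ref{thm:arch}, which asks for an improvement of Liouville's inequality at a single point. The corresponding problem for tori, Conjecture 1.3 in \cite{DH}, is not settled here either.

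\paragraph{Overview of the proofs} The mean of $\lambda_Y$ can only be spoiled by conjugates very close to $Y$. Following an idea of Habegger \cite{HabG}, we count them with his theorem on approximations to definable sets \cite{Hab}. If $\zeta$ has order $N$, it turns out that only conjugates with $\lambda_Y(\xi)>[K(\zeta):K]N^{-\epsilon}$ matter.

The main step is to show that such points repel each other. Since $K(\zeta)/K$ is abelian, two of them form a point of $A\times A$ of the same degree as $\zeta$, and this point is extremely close to $Y\times Y$, which has codimension two. In codimension two there are sections of very small height that vanish to high order, and the product formula then bounds the proximity. We construct them with Bost's slope method \cite{Bost}, using far more unknowns than equations as in \cite{AD}. Sections vanishing along a subvariety have also been used to bound greatest common divisors, see \cite{Bar}.

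The pair may lie in a torsion coset of small degree. We descend to this coset, in the spirit of the factorisation of $\zeta$ in \cite{DH}, so all estimates have to be polynomial in its degree. The argument fails only if the coset meets $Y\times Y$ in a divisor. A theorem of Checcoli and Viada \cite{CV} leaves finitely many possibilities for this.

For the application we argue as in \cite{BIR,DH,Sch}: the product formula forces every orbit of integral points to contain a point extremely close to $Y$ at some infinite place. If $\zeta$ is integral with respect to $[m](Y)$, then all points of $[m]^{-1}(O(\zeta))$ are integral with respect to $Y$. They form at least a power of $m$ orbits, whereas the repulsion allows only a bounded number of close points.

\paragraph{Organisation of the article} Section \ref{sec:notation} fixes the notation and recalls facts on heights. Section \ref{sec:galois} treats Galois orbits and Section \ref{sec:two} proves the repulsion. Theorem \ref{thm:arch} is proved in Section \ref{sec:one}, and Theorems \ref{thm:padic} and \ref{thm:Ih} in Section \ref{sec:Ih}.

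\section{Notation}\label{sec:notation}
All number fields lie in $\overline\Q\subseteq\C$. We write $\mathbf e(t)=e^{2\pi it}$, and $\nu_\zeta$ for the uniform probability measure on $O(\zeta)$. The letters $C$ and $c$ denote large and small positive constants which may change from line to line. They, and all implied constants, may depend on $K$, on the abelian varieties and on the fixed divisors called $Y$ or $Y_i$. They never depend on a torsion point, on the parameters $d,k,T,m$, or on the objects called $K'$ and $E_i$.

Let $X$ be an abelian variety of dimension $n\ge1$ over $K$ that extends to an abelian scheme $\mathcal X$ over $\Z_K$. We equip every line bundle on $\mathcal X$ with hermitian metrics of translation invariant curvature, scaled so that the zero section has height $0$. The resulting height is the canonical one and vanishes at torsion points. Let $K'/K$ be finite, let $s$ be a section of such a bundle over $\Z_{K'}$, and let $\zeta$ be a torsion point with $s(\zeta)\ne0$. Then
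\begin{equation}\label{eq:PF}
\sum_{\sigma:K'(\zeta)\to\C}\log\|s(\zeta)\|_\sigma=-\sum_p\sum_{\sigma:K'(\zeta)\to\C_p}\log\|s(\zeta)\|_\sigma\ge0,
\end{equation}
where the $p$-adic norms come from the model and are at most $1$. We omit $\sigma$ when it is the inclusion into $\C$.

Fix a symmetric ample line bundle $\mathcal L$ on $\mathcal X$ with generic fibre $L$. It defines degrees of subvarieties, the N\'eron--Tate height $\hat h$ and a flat metric on $X(\C)$. For a closed subvariety $Z$ let
$$\ell_Z(x)=\max\{0,-\log\dist(x,Z(\C))\},\qquad \ell_\emptyset=0.$$
Let $\cE_k=H^0(\mathcal X,\mathcal L^{k})\otimes\Z_{K'}$ with its $L^2$-norms, and let $\adeg$ be the Arakelov degree divided by $[K':\Q]$. For $P\in\cE_k$ we denote by $|P|$ the largest of its sup norms at the infinite places. By \eqref{eq:PF} we have $|P|\ge1$ if $P\ne0$. If $Z$ is defined over $K'$, then $\cE_k(Z,T)$ is the submodule of sections with multiplicity at least $T$ at every point of $Z(\overline\Q)$.

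For an irreducible subvariety $W\subseteq X_{\overline\Q}$ let $h(W)$ be the top arithmetic self-intersection number of $\mathcal L$ on the closure of $W$, divided by the degree of the field over which it is computed. We use the following known facts.

\begin{theorem}\label{thm:facts}
\begin{enumerate}
\item The module $\cE_k$ has rank $k^n\deg(X)/n!\ge k^n$, and $\adeg\cE_k\ge-Ck^n$.
\item If $P\in\cE_k$ does not vanish on $W$, then every component $W'$ of $W\cap\operatorname{div}(P)$ satisfies $h(W')\le kh(W)+\deg(W)\log|P|$.
\item We have $h(W)\ge0$, with equality exactly for torsion cosets. The points with $\hat h\le h(W)+1$ are Zariski dense in $W$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part 1 follows from the Riemann--Roch theorem and the formula of Moret-Bailly and Bost for the slope of $\cE_k$ \cite[\S4]{Bost}. Part 2 follows from the induction formula for heights \cite[\S3.2]{BGS}. Part 3 combines Zhang's theorem on successive minima \cite{Zh95} with his proof of the Bogomolov Conjecture \cite{Zh98}.
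\end{proof}

Let $Y\subseteq X$ be a geometrically irreducible divisor over $K$ with closure $\mathcal Y$. Let $s_Y$ be the canonical section of $\mathcal M=\cO(\mathcal Y)$. We put $\lambda_{Y,\sigma}=-\log\|s_Y\|_\sigma$ for complex and $p$-adic embeddings $\sigma$. Pulling back by $[2]$, the theorem of the cube and the projection formula show that the arithmetic intersection number $\mathcal L^n\cdot\mathcal M$ equals four times itself. So it vanishes, and the induction formula gives
\begin{equation}\label{eq:mahler}
\sum_{\sigma:K\to\C}\int\lambda_{Y,\sigma}\,d\mu=-\frac{[K:\Q]\,h(Y)}{\deg(X)}.
\end{equation}

\section{Galois orbits}\label{sec:galois}
In this section $A$ satisfies $(*)$. We prove equidistribution for Lipschitz functions and show that a coset of $A[m]$ meets many Galois orbits.

Write $A(\C)=\Lambda_{\mathbb R}/\Lambda$ for a lattice $\Lambda$. Let $\cO$ be the centre of $\End(A)$ and $F=\cO\otimes\Q$. Then $F$ is a product of CM fields and $\End(A)\otimes\Q=\End_F(\Lambda_\Q)$. A hat denotes the profinite completion. The main theorem of complex multiplication \cite[\S7]{ST}, applied to the simple factors of $A$, gives the following.

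\begin{theorem}\label{thm:CM}
The group $\mathrm{Gal}(\overline\Q/K)$ acts on $\Lambda_\Q/\Lambda$ through a homomorphism $\rho$ to $\widehat\cO^\times$, and $\rho\bar\rho$ takes values in $\widehat\Z^\times$. There is a multiplicative map $\psi:K\to F$ with $\psi(1)=1$, given by forms of degree $e=[K:\Q]/2$ with rational coefficients, such that $\psi(\widehat\Z_K^\times)$ is a subgroup of finite index in the image of $\rho$.
\end{theorem}

In particular $K(\zeta)/K$ is abelian for every torsion point $\zeta$. The image of $\rho$ contains the $e$-th powers of $\widehat\Z^\times$, so
\begin{equation}\label{eq:degree}
N^{1/2}\ll[K(\zeta):K]\le N^{2g}\qquad\text{if $\zeta$ has order }N.
\end{equation}
The values of $\psi$ span a subalgebra $F_0\subseteq F$. By Faltings's theorem on endomorphisms \cite{Fal} we have $\End_{F_0}(\Lambda_\Q)=\End_F(\Lambda_\Q)$, and hence $F_0=F$.

We also need the standard estimate for complete exponential sums \cite[Chapter 2]{ACK}. If $Q\in\Z[y_1,\dots,y_r]$ and no prime factor of $q$ divides all non-constant coefficients of $Q$, then
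\begin{equation}\label{eq:weyl}
\Big|q^{-r}\sum_{y\bmod q}\mathbf e(Q(y)/q)\Big|\ll q^{-c},
\end{equation}
with constants that depend only on $r$ and $\deg Q$.

For $\chi\in\operatorname{Hom}(\Lambda,\Z)$ let $\tilde\chi:\Lambda_\Q\to F$ be the $F$-linear map with $\Tr_{F/\Q}\circ\tilde\chi=\chi$, and let $|\chi|$ be the maximum norm in a fixed basis.

\begin{lemma}\label{lem:fourier}
Let $z\in\Lambda_\Q$ represent the torsion point $\zeta$ and let $\chi\ne0$. Let $q(\chi)$ be the least integer $q\ge1$ with $q\tilde\chi(z)\in\cO$. Then
$$q(\chi)\chi(z)\in\Z,\qquad\delta(\zeta)\ll q(\chi)|\chi|,\qquad|\nu_\zeta(\mathbf e\circ\chi)|\ll q(\chi)^{-c}.$$
\end{lemma}
\begin{proof}
The first claim is clear. Fix $v_0\in\Lambda$ with trivial annihilator in $F$, and an integer $a\ge1$ with $a\tilde\chi(\Lambda)\subseteq\cO$ for all $\chi$. Then $v\mapsto aq(\chi)\tilde\chi(v)v_0$ is a nonzero endomorphism of $A$ that kills $\zeta$. This proves the second claim.

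By Theorem \ref{thm:CM}, the number $\nu_\zeta(\mathbf e\circ\chi)$ is an average over $\sigma$ of the means of $\mathbf e(Q(y))$ over $y\in\widehat\Z_K^\times$. Here $Q(y)=\Tr(x\psi(y))$ with $x=\rho(\sigma)\tilde\chi(z)$, and we identify $(\Q\otimes\widehat\Z)/\widehat\Z$ with $\Q/\Z$. We regard $Q$ as a form in $r=[K:\Q]$ variables. As $F_0=F$, its coefficient vector is a fixed injective $\Q$-linear function of $x$. So the common denominator $q'$ of its coefficients satisfies $q'\gg q(\chi)$.

The mean is a product of local means of modulus at most $1$. Let $p^j$ exactly divide $q'$ with $j\ge1$. The units of $\Z_K\otimes\Z_p$ have measure at least $2^{-r}$, and their complement has measure at most $r/p$. So the local mean is $\ll p^{-cj}+p^{-1}$ by \eqref{eq:weyl}, which is enough if $j\le2e$. If $j>2e$ we split the units into classes $y_0+py$. The top degree part of $Q(y_0+py)$ is $p^eQ(y)$, so \eqref{eq:weyl} gives the bound $\ll p^{-c(j-e)}$. Hence every local mean is at most $\min\{1,Cp^{-cj}\}$, and the product is $\ll q'^{-c/2}$.
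\end{proof}

Let $\|f\|_{\rm Lip}$ be the sum of the sup norm and the Lipschitz constant of $f$.

\begin{lemma}\label{lem:equi}
Let $\zeta$ be a torsion point of order $N$. There is a unit vector $v\in\Lambda_{\mathbb R}$ such that for all Lipschitz functions $f$ on $A(\C)$ and all $u\in\mathbb R$
\begin{enumerate}
\item $|\nu_\zeta(f)-\mu(f)|\ll\|f\|_{\rm Lip}\,\delta(\zeta)^{-c}$,
\item $|\nu_\zeta(f)-\nu_\zeta(f(\cdot+uv))|\ll\|f\|_{\rm Lip}\,N^{-c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\|f\|_{\rm Lip}=1$. The Fej\'er mean of order $H$ approximates $f$ up to $O(H^{-1/2})$. It has $O(H^{2g})$ frequencies $\chi$, all with $|\chi|\le H$, and its coefficients have modulus at most $1$. By Lemma \ref{lem:fourier} the first difference is $\ll H^{-1/2}+H^{2g}(H/\delta(\zeta))^c$. We take for $H$ a small power of $\delta(\zeta)$.

For the second claim we may assume that $N$ is large. Put $R=N^{1/(8g)}$ and consider the $\chi$ with $|\chi|\le R$ and $q(\chi)\le R$. If $2g$ of them were linearly independent, the determinant of the forms $q(\chi)\chi$ would be a nonzero integer of size $O(N^{1/2})$ that kills $\zeta$. So they all vanish on some unit vector $v$. For $H\le R$ the second difference is then $\ll H^{-1/2}+H^{2g}R^{-c}$, and we take for $H$ a small power of $N$.
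\end{proof}

\begin{lemma}\label{lem:orbits}
Let $g\ge2$. For every torsion point $\zeta$ and every $m\ge1$ the set $[m]^{-1}(\zeta)$ meets $\gg m^c$ Galois orbits.
\end{lemma}
\begin{proof}
Let $m\xi=\zeta$ and represent $\xi$ by $z\in\Lambda_\Q$ with trivial annihilator in $F$. If $\sigma\xi\in\xi+A[m]$, then $y=m(\rho(\sigma)-1)z$ lies in $\widehat\Lambda$, and its class modulo $m$ determines $\sigma\xi$.

We claim that all these $y$ are zeros of one nonzero rational polynomial $Q$ of degree at most $2$ without constant term. If $Fz\ne\Lambda_\Q$ we take a linear form that vanishes on $Fz$. Otherwise the subalgebra $F^+$ fixed by conjugation has dimension $g\ge2$. Choose a nonzero linear form $\phi$ on $F^+$ with $\phi(1)=0$ and put
$$Q(xz)=\phi\big((1+x/m)(1+\bar x/m)\big)\qquad\text{for }x\in F.$$
This is nonzero because the norms span $F^+$. It vanishes at $y$ because $\rho\bar\rho$ takes values in $\widehat\Z$.

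We scale $Q$ to have coprime integer coefficients. By \eqref{eq:weyl} its number of zeros modulo $m$ is
$$\frac1m\sum_{j\bmod m}\ \sum_{y\bmod m}\mathbf e(jQ(y)/m)\ll m^{2g-1}\sum_{q\mid m}q^{1-c}\ll m^{2g-c/2}.$$
So each orbit contains $O(m^{2g-c/2})$ of the $m^{2g}$ points of $[m]^{-1}(\zeta)$.
\end{proof}

\section{Torsion points near two divisors}\label{sec:two}
The aim of this section is Theorem \ref{thm:repulsion}, which says that two torsion points extremely close to divisors must be related by one of finitely many correspondences.

\subsection{Preparatory results}
Let $X$ be as in Section \ref{sec:notation}. We collect analytic and arithmetic estimates for sections. The first lemma holds equally at every infinite place.

\begin{lemma}\label{lem:analytic}
Let $k\ge1$. Let $s\ne0$ be a holomorphic section of a hermitian line bundle on $X(\C)$ whose curvature is translation invariant and lies between $0$ and $k$ times that of $L$. Then the following hold.
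\begin{enumerate}
\item We have $\|s\|_\infty\ll k^{n/2}\|s\|_{L^2}$.
\item Suppose that $s$ has multiplicity at least $t$ at $y$. In fixed linear coordinates, its Taylor coefficients of degree $t$ at $y$ have norm at most $(Ck)^t\|s\|_\infty$. Moreover $\|s(x)\|\le(Ck\dist(x,y))^t\|s\|_\infty$ for all $x$.
\item There is a ball of radius $c/k$ on which $s$ has no zero.
\item For all $x$ we have $\log(\|s\|_\infty/\|s(x)\|)\ll k\,(1+\ell_{\operatorname{div}(s)}(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pull the bundle back to $\C^n$ by $z\mapsto y+z$. It has a holomorphic frame of norm $e^{-H(z)}$, where $H$ is a hermitian form with $0\le H(z)\le Ck|z|^2$. So $s$ corresponds to an entire function $f$ with
$$\|s(y+z)\|\le|f(z)|\le e^{Ck|z|^2}\|s(y+z)\|.$$
On the ball of radius $k^{-1/2}$ the mean value inequality gives 1, while Cauchy's inequality and the Schwarz lemma give 2.

Now let $y$ be a point where $\|s\|$ is maximal, and normalise $|f(0)|=1$. The derivative of $f$ is $O(k^{1/2})$ on that ball, which gives 3. For 4 let $R$ exceed the diameter of $X(\C)$ and restrict $f$ to the complex line through $0$ and a lift of $x$ of length at most $R$. We have $|f|\le e^{Ck}$ on the disc of radius $4R$. By Jensen's formula $f$ has $O(k)$ zeros in the disc of radius $2R$. Each has distance at least $\dist(x,\operatorname{div}(s))$ from the lift of $x$. We divide $f$ by the Blaschke product of these zeros and apply Harnack's inequality to the quotient.
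\end{proof}

\begin{definition}
Let $d\ge2$ be an integer. A finite extension $K'$ of $K$ has complexity at most $d$ if its degree over $\Q$ and its root discriminant are at most $d$. A reduced divisor $E$ on $X_{\overline\Q}$ has complexity at most $d$ if $\deg E\le d$ and the points with $\hat h\le d$ are Zariski dense in $E$.
\end{definition}

\begin{lemma}\label{lem:slope}
Let $Z\subseteq X$ be closed and defined over $K'$, and suppose that the points with $\hat h\le d_1$ are Zariski dense in $Z$. If $\cE_k(Z,T)$ has corank $u$ in $\cE_k$, then
$$\adeg\cE_k(Z,T)\ge-Ck^n-u\,(kd_1+CT\log2k),$$
where $C$ does not depend on $Z$ or $d_1$.
\end{lemma}
\begin{proof}
The locus where a section has multiplicity at least $T$ is Zariski closed. So $\cE_k(Z,T)$ is cut out by the conditions at finitely many points $x$ with $\hat h(x)\le d_1$. After a base change, which preserves $\adeg$, these points are rational.

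We impose the vanishing of one Taylor coefficient at a time, in order of increasing degree, and skip the redundant conditions. We use coordinates dual to a fixed $K$-basis of $\operatorname{Lie}(X)$ contained in $\operatorname{Lie}(\mathcal X)$. This gives a flag of length $u$ from $\cE_k$ to $\cE_k(Z,T)$. Each step is the kernel of a linear map which sends a section of multiplicity at least $t$ at $x$ to a coefficient of its jet of order $t$, where $t<T$. Since $\mathcal X$ is smooth, this jet lies in $\operatorname{Sym}^t(x^*\Omega_{\mathcal X})\otimes x^*\mathcal L^k$. So the map takes values in $x^*\mathcal L^k$. By Lemma \ref{lem:analytic} its archimedean norms are at most $(2k)^{CT}$. Hence each quotient of the flag has degree at most $k\hat h(x)+CT\log2k$, and we conclude with Theorem \ref{thm:facts}.
\end{proof}

\begin{lemma}\label{lem:minkowski}
Let $K'$ have complexity at most $d$. Let $\mathcal W\subseteq\cE_k$ be a submodule of rank $w\ge1$ with $\adeg\mathcal W\ge-\Delta$, where $\Delta\ge0$. Then $\mathcal W$ contains $P\ne0$ with $\log|P|\le\Delta/w+C\log(kd)$. Moreover $\mathcal W\otimes\Q$ is spanned over $\Q$ by elements of $\mathcal W$ with $\log|P|\le d\,(\Delta+Cw\log(kd))$.
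\end{lemma}
\begin{proof}
We regard $\mathcal W$ as a euclidean lattice of rank $r=w[K':\Q]$. Its covolume is at most $e^{\Delta[K':\Q]}d^{r/2}$. By Minkowski's second theorem and Lemma \ref{lem:analytic} there are independent $P_1,\dots,P_r\in\mathcal W$ with $\sum_i\log|P_i|\le[K':\Q](\Delta+Cw\log(kd))$. All terms of the sum are nonnegative, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:nonvanishing}
Let $X$ satisfy $(*)$, let $[K':\Q]\le d$ with $d\ge2$, and let $P\in\cE_k\setminus\{0\}$. If $\zeta\in X$ is a torsion point with $\delta(\zeta)\ge(kd)^C$, then $P(\zeta)\ne0$.
\end{lemma}
\begin{proof}
The norm of $P$ from $K'$ to $K$ is a nonzero section of $L^{k[K':K]}$ over $K$. By Lemma \ref{lem:analytic} it has no zero on some ball of radius $c/(kd)$. Lemma \ref{lem:equi}, applied to a bump function, shows that this ball meets $O(\zeta)$. So the norm vanishes nowhere on $O(\zeta)$.
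\end{proof}

\subsection{The auxiliary section}
We construct a section of very small height which is tiny wherever two given divisors are both near.

\begin{lemma}\label{lem:aux}
Let $E_1,E_2$ be reduced divisors on $X$, defined over $K'$ and without a common component. Suppose that $K',E_1,E_2$ have complexity at most $d$. Then there are $k\le d^C$ and $P\in\cE_k\setminus\{0\}$ with $|P|\le d^C$ and
$$\log\|P(x)\|\le d^C-d\min\{\ell_{E_1}(x),\ell_{E_2}(x)\}\qquad\text{for all }x\in X(\C).$$
\end{lemma}
\begin{proof}
The hermitian form of $E_i$ is semipositive, and its trace with respect to that of $L$ is $n\deg(E_i)/\deg(X)\le nd$. So $ndL-E_i$ is nef. In particular $kL-j_1E_1-j_2E_2$ is ample if $j_1,j_2\ge0$ and $k>nd(j_1+j_2)$. For $n\ge2$ we also get $E_1\cdot E_2\cdot L^{n-2}\le nd^2$. Put $Z=E_1\cap E_2$.

We first bound the height of $Z$. Twice an ample bundle on $X$ has no base points. So for $k_0=2nd+2$ the common zero set of $\cE_{k_0}(E_i,2)$ is $E_i$. By Lemmas \ref{lem:slope} and \ref{lem:minkowski}, $E_i$ is therefore cut out by sections in $\cE_{k_0}$ with $\log|P|\le d^C$. We apply part 2 of Theorem \ref{thm:facts} first to $X$, with a section vanishing on $E_2$, and then to each component of $E_2$, with a section vanishing on $E_1$. This shows that all components of $Z$ have height at most $d^C$. By part 3 there is an integer $d_1$ with $d\le d_1\le d^C$ such that the points with $\hat h\le d_1$ are Zariski dense in $Z$.

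Now put $T=nd^4$ and $k=T^3d_1$. The module $\cE_k(Z,T)$ contains $\cE_k(E_1,T)+\cE_k(E_2,T)$. By the Riemann--Roch theorem its corank $u$ satisfies
\begin{align*}
u&\le\frac1{n!}\Big((kL)^n-(kL-TE_1)^n-(kL-TE_2)^n+(kL-TE_1-TE_2)^n\Big)\\
&\le nd^2T^2k^{n-2}\le k^{n-1}/d_1.
\end{align*}
For the second inequality, note that the bracket vanishes if $n=1$. If $n\ge2$ it is the integral of $n(n-1)E_1\cdot E_2\cdot(kL-t_1E_1-t_2E_2)^{n-2}$ over $[0,T]^2$, and all classes involved are nef. So $\cE_k(Z,T)$ has rank at least $k^n/2$, and its degree is at least $-Ck^n$ by Lemma \ref{lem:slope}. Lemma \ref{lem:minkowski} yields a nonzero $P\in\cE_k(Z,T)$ with $|P|\le d^C$.

It remains to estimate $P(x)$. The scheme $dE_1\cap dE_2$ is a local complete intersection, so it has no embedded points. Its length at each generic point is at most $d^2\cdot nd^2=T$. Hence $P$ vanishes on this scheme. The bundle $kL-dE_1-dE_2$ is ample and so has no $H^1$. The Koszul sequence now shows that
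$$P\in(\cE_k(E_1,d)+\cE_k(E_2,d))\otimes\Q.$$
By Lemmas \ref{lem:slope} and \ref{lem:minkowski} this space has a $\Q$-basis $b_1,\dots,b_r$ with $r\le d^C$ and $\log|b_j|\le d^C$, where each $b_j$ lies in one of the two modules. Nonzero elements of $\cE_k$ have euclidean length at least $d^{-C}$. By Minkowski's first theorem the lattice spanned by the $b_j$ thus has covolume at least $\exp(-d^C)$. Cramer's rule and Hadamard's inequality give $P=\sum_ja_jb_j$ with $|a_j|\le\exp(d^C)$. Finally, part 2 of Lemma \ref{lem:analytic} gives $\log\|b_j(x)\|\le d^C-d\,\ell_{E_i}(x)$ whenever $b_j\in\cE_k(E_i,d)$.
\end{proof}

\begin{lemma}\label{lem:gcd}
In the situation of Lemma \ref{lem:aux} suppose that $X$ satisfies $(*)$. There is a constant $C_0$, depending only on $X$ and $K$, such that every torsion point $\zeta\in X$ with $\delta(\zeta)\ge d^{C_0}$ satisfies
$$\sum_\xi\max\big\{0,\min\{\ell_{E_1}(\xi),\ell_{E_2}(\xi)\}-d^{C_0}\big\}\le C_0\,[K'(\zeta):\Q]\,\frac{\log d}d,$$
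where $\xi$ runs over the conjugates of $\zeta$ over $K'$.
\end{lemma}
\begin{proof}
The section $P$ of Lemma \ref{lem:aux} does not vanish at $\zeta$ by Lemma \ref{lem:nonvanishing}. We apply \eqref{eq:PF} to it. At the conjugates that contribute to the sum we use the estimate for $\|P(x)\|$, and at all other embeddings we use $|P|\le d^C$.
\end{proof}

\subsection{Descent to a torsion coset}
Lemma \ref{lem:gcd} saves a power of $\delta(\zeta)$, but we need a power of the order of $\zeta$. We get it by passing to a smaller abelian variety.

Let $X$ satisfy $(*)$. Choose one simple abelian subvariety in each isogeny class that occurs in $X$. Let $\mathcal P$ be the finite set of products of these, with repetitions, of dimension at most $\dim X$. They satisfy $(*)$. We include the zero variety, on which we put $\delta=\infty$.

\begin{definition}
A $d$-presentation of a torsion point $\xi\in X$ is an equation $\xi=\iota(\zeta)+\tau$ of the following kind. The point $\tau\in X$ has order at most $d$, the point $\zeta$ is a torsion point of some $X'\in\mathcal P$, and $\iota:X'\to X$ is a homomorphism. The order of $\ker\iota$ and the operator norm of $\iota$ on tangent spaces are at most $d$, and $\hat h(x)\le d\,\hat h(\iota(x))$ for all $x\in X'(\overline\Q)$.
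\end{definition}

\begin{lemma}\label{lem:descent}
For every $\Theta\ge1$ there is $C_\Theta$ with the following property. If $R$ is large, then every torsion point $\xi\in X$ has a $d$-presentation with $R\le d\le R^{C_\Theta}$ and $\delta(\zeta)\ge d^\Theta$.
\end{lemma}
\begin{proof}
A fixed isogeny from a member of $\mathcal P$ onto $X$ gives a presentation with $d=\lceil R\rceil$. Suppose that we have a $d$-presentation with $\delta(\zeta)<d^\Theta$, and write $X'=B_1\times\dots\times B_r$ with simple factors. A nonzero row of an endomorphism that kills $\zeta$ gives, after renumbering, a relation $\sum_j\alpha_j(\zeta_j)=0$ with $\alpha_j:B_j\to B_1$ and $\alpha_1\ne0$. Multiplying by $\deg(\alpha_1)\alpha_1^{-1}$ we may assume that $\alpha_1=a$ is a positive integer and that all $\alpha_j$ have norm at most $d^{C\Theta}$. Put $X''=B_2\times\dots\times B_r$ and
$$\jmath:X''\to X',\qquad(x_2,\dots,x_r)\mapsto\Big(-\sum_{j\ge2}\alpha_j(x_j),\,ax_2,\dots,ax_r\Big).$$
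Choose $\zeta''$ with $a\zeta''=(\zeta_2,\dots,\zeta_r)$. Then $\tau'=\zeta-\jmath(\zeta'')$ is killed by $a$. The composition of $\jmath$ with the projection to $X''$ is $[a]$. Therefore $\xi=\iota\jmath(\zeta'')+(\iota(\tau')+\tau)$ is a $d^{C\Theta}$-presentation. The dimension has dropped, so the process stops after at most $\dim X$ steps.
\end{proof}

\subsection{Repulsion}
We need the Zilber--Pink Conjecture in codimension two. The following statement is the main theorem of Checcoli and Viada \cite{CV}, on anomalous subvarieties of relative codimension one, combined with Raynaud's theorem.

\begin{theorem}\label{thm:ZP}
Let $V$ be an irreducible subvariety of codimension $2$ of a CM abelian variety over $\overline\Q$, not contained in a proper torsion coset. Call $W$ anomalous if it is a component of $V\cap H$ for a torsion coset $H$ and $\dim W\ge\dim H-1$. Then there are only finitely many maximal anomalous subvarieties.
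\end{theorem}

\begin{theorem}\label{thm:repulsion}
Let $A_1,A_2$ have dimension at least $2$ and suppose that $X=A_1\times A_2$ satisfies $(*)$. Let $Y_i\subseteq A_i$ be ample and geometrically irreducible divisors over $K$. There are $\epsilon\in(0,1/4]$, $\delta_0\ge1$ and a finite set $\mathcal H$ of torsion cosets of $X$ with the following properties.
\begin{enumerate}
\item Each $H\in\mathcal H$ is finite and surjective over both $A_1$ and $A_2$, and $H\cap(Y_1\times Y_2)$ has a component of codimension one in $H$.
\item Let $\xi=(\xi_1,\xi_2)$ be a torsion point of order $N$. If $\delta(\xi_i)\ge\delta_0$ and $\lambda_{Y_i}(\xi_i)\ge[K(\xi):K]N^{-\epsilon}$ for $i=1,2$, then $\xi$ lies on some $H\in\mathcal H$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $V=Y_1\times Y_2$ and let $p_i:X\to A_i$ be the projections. As $Y_i$ is ample and $\dim A_i\ge2$, the variety $V$ lies in no proper coset. For each maximal anomalous subvariety $W^*$ of $V$ let $H^*$ be the smallest torsion coset containing it. Let $\mathcal H$ consist of those $H^*$ that surject onto both factors. This set is finite by Theorem \ref{thm:ZP}.

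Let $H^*\in\mathcal H$. Then $W^*$ has codimension one in $H^*$, so it is a component of $H^*\cap p_i^{-1}(Y_i)$ for both $i$. Hence $p_2(W^*)=Y_2$, and $W^*$ is stable under the identity component $B$ of the kernel of $p_1$ on the abelian subvariety underlying $H^*$. So $p_2(B)$ stabilises the ample divisor $Y_2$, which forces $B=0$. The same holds with the indices exchanged. This proves 1.

Now let $\xi$ be as in 2 and put $\mathfrak n=[K(\xi):K]$. We will choose a constant $b$, put $\Theta=bC_0$ with $C_0$ valid for all members of $\mathcal P$, then choose $\epsilon$ small and finally $\delta_0$ large. In particular $N$ is large, and $\xi_i\notin Y_i$ by Raynaud's theorem. The constants $C$ below do not depend on these choices.

Lemma \ref{lem:descent} with $R=N^\epsilon$ gives a $d$-presentation $\xi=\iota(\zeta)+\tau$ with $\zeta\in X'$ and
$$N^\epsilon\le d\le N^{\epsilon C_\Theta},\qquad\delta(\zeta)\ge d^\Theta.$$
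By \eqref{eq:degree}, if $\epsilon$ is small then $\mathfrak n$ and $N$ exceed each of the finitely many powers of $d$ that occur below. In particular $X'\ne0$. Put $H=\iota(X')+\tau$ and $K'=K(\tau)$. The extension $K'/K$ is Galois of degree at most $d^C$, and it is unramified away from the order of $\tau$. By the discriminant bound in \cite[\S1]{Ser} it has complexity at most $d^C$.

Let $s_i$ be the pull-back of $s_{Y_i}$ under $x\mapsto p_i(\iota(x)+\tau)$. It does not vanish at $\zeta$. Let $E_i\subseteq X'$ be its zero set, so that $\deg E_i\le d^C$. We have $h(H)=0$ and $\deg H\le d^C$, and $p_i^{-1}(Y_i)$ is cut out by finitely many fixed sections. By Theorem \ref{thm:facts} the points with $\hat h\le d^C$ are Zariski dense in $H\cap p_i^{-1}(Y_i)$. So every $K'$-irreducible component of $E_i$ has complexity at most $d^C$.

The sup norms of $s_i$ at all infinite places are bounded by a constant. So \eqref{eq:PF} gives $\log\|s_i\|_\infty\ge-C[K':\Q]$. Part 4 of Lemma \ref{lem:analytic}, with $k=Cd^2$, yields
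$$\mathfrak n/d-d^C\le\lambda_{Y_i}(\xi_i)-d^C\ll d^2(1+\ell_{E_i}(\zeta)).$$
Hence there are $K'$-irreducible components $E_i'$ of $E_i$ with
\begin{equation}\label{eq:close}
\ell_{E_i'}(\zeta)\ge\mathfrak n\,d^{-C}\qquad\text{for }i=1,2.
\end{equation}
Suppose that $E_1'\ne E_2'$. We have $[K'(\zeta):\Q]\le\mathfrak nd^C$. Lemma \ref{lem:gcd} with $d^b$ in place of $d$ gives
$$\mathfrak n\,d^{-C}\le d^{bC_0}+C_0\,\mathfrak n\,d^{C-b}\,b\log d.$$
This is false if $b$ is large and $\epsilon$ is small. So $E_1'=E_2'$.

Let $W$ be the image in $H$ of a geometric component of $E_1'$ nearest to $\zeta$. Then $W\subseteq V$ and $W$ has codimension one in $H\not\subseteq V$. So $W$ is anomalous. By \eqref{eq:close} we have $\dist(\xi,W)\le d\exp(-\mathfrak nd^{-C})$. The torsion cosets in $V$ lie in finitely many maximal ones, and a point of order $N$ outside $V$ has distance $\gg1/N$ from these. So $W$ is not a torsion coset. Therefore $H$ is the smallest torsion coset containing $W$.

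Choose a maximal anomalous $W^*\supseteq W$. Then $\xi\in H\subseteq H^*$. As $\delta_0$ is large and there are finitely many $H^*$, the torsion coset $p_i(H^*)$ containing $\xi_i$ cannot be proper. So $H^*\in\mathcal H$.
\end{proof}

\section{Torsion points near one divisor}\label{sec:one}
In this section $A$ and $Y$ are as in Theorem \ref{thm:arch}, and $\lambda=\lambda_Y$. We show that only extremely close conjugates can disturb the mean of $\lambda$, and then deduce the theorem.

\subsection{Counting close conjugates}
By Lemma \ref{lem:analytic} we have $\ell_Y-C\le\lambda\le C(1+\ell_Y)$. Let $Z$ be the union of all translates of nonzero abelian subvarieties contained in $Y$. Since $Y$ has finite stabiliser, Kawamata's theorem \cite{Kaw} says that $Z$ is a proper Zariski closed subset of $Y$. It is defined over $K$.

\begin{lemma}\label{lem:moderate}
There is $\eta>0$ such that for all torsion points $\zeta$ of order $N$ and all $t\ge1$
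$$\nu_\zeta\{\lambda>t\text{ and }\ell_Z\le\eta t\}\ll e^{-ct}+e^tN^{-c}.$$
\end{lemma}
\begin{proof}
We may assume that $t$ is large. Let $\vartheta$ be a theta function with divisor $Y$ and write $\vartheta(x+zv)=\sum_ja_j(x,v)z^j$. Here $x$ lies in a closed ball that covers $A(\C)$ and $v$ is a unit vector. The conditions $a_0=\dots=a_j=0$ define a decreasing sequence of Zariski closed subsets of $A\times\mathbb P^{g-1}$. It is constant from some $j=J\ge1$ on. If all $a_j(x,v)$ vanish, then $Y$ contains the Zariski closure of the image of $x+\C v$, and so $x$ lies above $Z$. The \L ojasiewicz inequality therefore gives
$$\max_{j\le J}|a_j(x,v)|\gg e^{-C\ell_Z(x)}.$$

Put $r=e^{-t/(J+1)}$. If $\eta$ is small and $\ell_Z(x)\le2\eta t$, then this maximum is $\gg r^{1/2}$. For $u\in[0,1]$ the function $\vartheta(x+urv)$ then equals, up to $O(r^{J+1})$, a polynomial in $u$ of degree at most $J$ with a coefficient of size $\gg r^{J+1/2}$. Hence
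\begin{equation}\label{eq:sublevel}
\text{the set of $u\in[0,1]$ with }\lambda(x+urv)\ge t-1\text{ has measure }\ll r^{1/(2J)}.
\end{equation}

Choose a function $0\le f\le1$ with $\|f\|_{\rm Lip}\ll e^t$ which equals $1$ on the set in the lemma and is supported where $\lambda\ge t-1$ and $\ell_Z\le\eta t+1$. Let $v$ be given by Lemma \ref{lem:equi}. We may assume that $\eta<1/(J+1)$. Then $f(x+urv)\ne0$ with $u\in[0,1]$ implies $\ell_Z(x)\le2\eta t$. By \eqref{eq:sublevel} we get $\int_0^1f(x+urv)\,du\ll e^{-ct}$ for every $x$. We integrate this against $\nu_\zeta$ and apply part 2 of Lemma \ref{lem:equi}.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\epsilon>0$ there is $\theta>0$ such that for all $N\ge2$ and $w\ge\theta^{-1}\log N$
$$\#\{x\in A[N]:\ell_Y(x)>w\text{ and }\ell_Z(x)\le\theta w\}\ll_\epsilon N^\epsilon.$$
\end{lemma}
\begin{proof}
Let $U\subseteq\mathbb R^{2g}$ be closed and definable in $\mathbb R_{\rm an}$, and let $U^{\rm alg}$ be the union of its connected semi-algebraic subsets of positive dimension. Habegger \cite[Theorem 2 of the arXiv version]{Hab} proved that there is $\theta>0$ with the following property, uniformly in $\beta\ge\theta^{-1}$. The number of rational points of height at most $N$ which are within $N^{-\beta}$ of $U$ but not within $N^{-\theta\beta}$ of $U^{\rm alg}$ is $O(N^\epsilon)$.

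We identify $\Lambda$ with $\Z^{2g}$ and take for $U$ the preimage of $Y(\C)$ in $[-1,2]^{2g}$. Then $U^{\rm alg}$ lies above $Z$ by \cite[Theorem 2.1]{PZ}. Points of $A[N]$ lift to rational points of $[0,1]^{2g}$ of height at most $N$. The lemma follows after decreasing $\theta$.
\end{proof}

\subsection{Main theorem}
We combine the two counting results with Lemma \ref{lem:gcd}, which takes care of the conjugates near $Z$.

\begin{lemma}\label{lem:mean}
For every $\epsilon\in(0,1/4]$ there is $\kappa>0$ such that for all torsion points $\zeta$ of order $N$ with $\delta(\zeta)$ large, and with $\mathfrak n=[K(\zeta):K]$,
$$\frac1{\mathfrak n}\sum_{\substack{\xi\in O(\zeta)\\ \lambda(\xi)\le\mathfrak nN^{-\epsilon}}}\lambda(\xi)=\int\lambda\,d\mu+O_\epsilon(\delta(\zeta)^{-\kappa}).$$
\end{lemma}
\begin{proof}
In this proof the constants may depend on $\epsilon$. Write $\delta=\delta(\zeta)$ and note that $\delta\ll N$. The function $\min\{\lambda,t\}$ has Lipschitz norm $O(e^t)$. Since $e^{c\lambda}$ is integrable for small $c$, part 1 of Lemma \ref{lem:equi} gives
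\begin{equation}\label{eq:trunc}
\nu_\zeta(\min\{\lambda,t\})=\int\lambda\,d\mu+O(e^{-ct}+e^t\delta^{-c}).
\end{equation}
Subtracting this for $t$ and $t-1$ shows that $\nu_\zeta\{\lambda>t\}$ is bounded by the same error term. Fix $\gamma>0$ smaller than half of the exponents $c$ in \eqref{eq:trunc} and in Lemma \ref{lem:moderate}. Put $t_0=\gamma\log\delta$ and $t_1=\gamma\log N$. Then $\nu_\zeta\{\lambda>t_0\}\ll\delta^{-c}$, and $t_0<\mathfrak nN^{-\epsilon}$ by \eqref{eq:degree}. So it suffices to show that the sum of $\lambda$ over
$$\Omega=\{\xi\in O(\zeta):t_0<\lambda(\xi)\le\mathfrak nN^{-\epsilon}\}$$
is $O(\mathfrak n\delta^{-c})$. We choose a large constant $C_2$ and then a much larger constant $C_1$, and we split $\Omega$ into three parts.

First consider the points with $\lambda\le C_1\ell_Z$. Fix a reduced divisor $E$ over $K$ that contains $Z$ but not $Y$. Then $\ell_Z\le\min\{\ell_Y,\ell_E\}$. For all large $d$ with $d^{C_0}\le\delta$, Lemma \ref{lem:gcd} gives
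$$\sum_{\xi\in\Omega}\ell_Z(\xi)\ll d^{C_0}\#\Omega+\mathfrak n\frac{\log d}d.$$
Since $\#\Omega\ll\mathfrak n\delta^{-c}$, taking for $d$ a small power of $\delta$ gives the required bound.

Next consider the points with $C_1\ell_Z<\lambda\le C_2\log N$. If $t<\lambda\le t+1$ with $t\ge1$, then $\ell_Z\le\eta t$. In any case $\ell_Z\le\eta t_1$. We apply Lemma \ref{lem:moderate} to the values $t=t_0,t_0+1,\dots$ up to $t_1$, and once more to $t=t_1$. So these points contribute
$$\ll\mathfrak n\sum_t(t+1)(e^{-ct}+N^{-c})+\mathfrak nN^{-c}\log N\ll\mathfrak n\delta^{-c}.$$

The remaining points satisfy $\max\{C_1\ell_Z,C_2\log N\}<\lambda\le N^{2g}$. For them $\ell_Y$ and $\lambda$ are comparable. So they are covered by $O(\log N)$ dyadic ranges $w<\ell_Y\le2w$, and Lemma \ref{lem:count} with $\epsilon/2$ applies to each range. Their number is $O(N^{\epsilon/2}\log N)$, and each contributes at most $\mathfrak nN^{-\epsilon}$.
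\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arch}]
We apply Theorem \ref{thm:repulsion} with $A_1=A_2=A$ and $Y_1=Y_2=Y$. Let $M$ be the sum of the degrees of the first projections $H\to A$ for $H\in\mathcal H$. Let $\zeta$ have order $N$ and put
$$\mathcal B=\{\xi\in O(\zeta):\lambda(\xi)>[K(\zeta):K]N^{-\epsilon}\}.$$
Lemma \ref{lem:mean} gives the asymptotic formula. If $\xi_1,\xi_2\in\mathcal B$, then $(\xi_1,\xi_2)$ has order $N$. It generates $K(\zeta)$ because $K(\zeta)/K$ is Galois. So it lies on some $H\in\mathcal H$. Fixing $\xi_1$ we find $\#\mathcal B\le M$.

For the last claim we may enlarge $K$ so that it is stable under complex conjugation and $A\times A^c$ satisfies $(*)$. This splits $O(\zeta)$ into orbits whose fields are again stable. We apply Theorem \ref{thm:repulsion} to $(A,Y)$ and $(A^c,Y^c)$ and define $\mathcal B$ with the new $\epsilon$.

Suppose that $H=B+\tau$ belongs to $\mathcal H$, where $B$ is an abelian subvariety and $\tau$ has order $r$. Then $x\mapsto(rx,0)$ and $y\mapsto(0,-ry)$ induce isogenies from $A$ and $A^c$ to $(A\times A^c)/B$ under which $Y$ and $Y^c$ have the same image. This is excluded, so $\mathcal H$ is empty. But for $\xi\in\mathcal B$ the point $(\xi,\xi^c)$ generates $K(\zeta)$ and satisfies the hypothesis of Theorem \ref{thm:repulsion}. Hence $\mathcal B=\emptyset$.
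\end{proof}

\section{Ih's Conjecture}\label{sec:Ih}
In this last section we prove Theorems \ref{thm:padic} and \ref{thm:Ih}. Changing the model or extending $K$ only enlarges $S$, so we may assume $(*)$ and use the abelian scheme as our model. A point $\xi\notin Y$ is then $S$-integral with respect to $Y$ if and only if $\lambda_{Y,\sigma}(\xi)=0$ for all $p\notin S$ and all $\sigma:K(\xi)\to\C_p$.

\subsection{$p$-adic part}
We use an auxiliary section again, with the fibre above $p$ in the role of the second divisor. The constants in this subsection may depend on $p$.

\begin{proof}[Proof of Theorem \ref{thm:padic}]
Let $T$ be a large integer and $k=T^2$. By the Riemann--Roch theorem $\cE_k(Y,T)$ has corank $O(Tk^{g-1})$. So the module $\mathcal W=\cE_k(Y,T)+p^T\cE_k$ has full rank and $\adeg\mathcal W\ge-Ck^g$. By Lemma \ref{lem:minkowski} it contains $P\ne0$ with $\log|P|\ll\log T$.

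The abelian scheme is regular, so elements of $\cE_k(Y,T)$ are divisible by $s_Y^T$. Hence for every $\sigma:K(\zeta)\to\C_p$
$$-\log\|P(\zeta)\|_\sigma\ge T\min\{\lambda_{Y,\sigma}(\zeta),\log p\}.$$
We take for $T$ a small power of $\delta(\zeta)$. Then $P(\zeta)\ne0$ by Lemma \ref{lem:nonvanishing}, and \eqref{eq:PF} gives
$$\sum_{\sigma:K(\zeta)\to\C_p}\min\{\lambda_{Y,\sigma}(\zeta),\log p\}\ll[K(\zeta):K]\frac{\log T}T.$$
Scanlon \cite{Sca} proved the Tate--Voloch Conjecture for semiabelian varieties over $\overline{\Q}_p$. In our situation it says that $\lambda_{Y,\sigma}$ is bounded on the torsion points outside $Y$. Since $\delta(\zeta)$ is large we have $\zeta\notin Y$. So $\lambda_{Y,\sigma}(\zeta)\ll\min\{\lambda_{Y,\sigma}(\zeta),\log p\}$, and the theorem follows.
\end{proof}

\subsection{Archimedean part}
We show that an integral torsion point is extremely close to the divisor at some infinite place.

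\begin{lemma}\label{lem:spike}
Let $A,Y$ be as in Theorem \ref{thm:arch} and $\epsilon\in(0,1/4]$. Let $\xi$ be a torsion point of order $N$ that is $S$-integral with respect to $Y$. If $\delta(\xi)$ is large in terms of $A,Y,S$ and $\epsilon$, then there is $\sigma:K(\xi)\to\C$ with $\lambda_{Y,\sigma}(\xi)>[K(\xi):K]N^{-\epsilon}$.
\end{lemma}
\begin{proof}
Suppose not. We divide \eqref{eq:PF} for $s_Y$ by $[K(\xi):K]$. The primes outside $S$ contribute nothing, and those in $S$ contribute $O(\delta(\xi)^{-\kappa})$ by Theorem \ref{thm:padic}. At the infinite places we apply Lemma \ref{lem:mean} to each conjugate of $(A,Y)$, and by assumption no term is left out. We get
$$\sum_{\sigma:K\to\C}\int\lambda_{Y,\sigma}\,d\mu=O(\delta(\xi)^{-\kappa}).$$
But $Y$ is not a torsion coset. So the left hand side is a negative constant by \eqref{eq:mahler} and Theorem \ref{thm:facts}.
\end{proof}

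\subsection{Proof of Theorem \ref{thm:Ih}}
It remains to compare the number of Galois orbits with the number of close points.

\begin{proof}[Proof of Theorem \ref{thm:Ih}]
Let $Y$ be a component of $D$ that is not a torsion coset. It suffices to treat $D=Y$, and we may assume that $Y$ is defined over $K$. Let $\pi:A\to A'$ be the quotient by the identity component of the stabiliser of $Y$. Then $[m](Y)=\pi^{-1}([m](\pi Y))$. The map $\pi$ extends to a flat morphism of abelian schemes, so taking preimages commutes with taking closures. Hence $\pi$ maps $S$-integral points for $[m](Y)$ to $S$-integral points for $[m](\pi Y)$. So we may assume that $Y$ has finite stabiliser, which means that $Y$ is ample. If $g=1$, then $[m](Y)$ is a point of infinite order and the claim is the theorem of Baker, Ih and Rumely \cite{BIR}. Let $g\ge2$.

For each of the embeddings of $K$ into $\C$ fix an extension $\sigma$ to $\overline\Q$, and apply Theorem \ref{thm:repulsion} to two copies of $(\sigma A,\sigma Y)$. Let $\epsilon$ be the smallest exponent obtained. Let $M$ bound the total degree over the first factor of each of the resulting sets $\mathcal H$. By Lemma \ref{lem:orbits} there is $m_0$ such that for $m\ge m_0$ and every torsion point $\zeta$ the set
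$$\Sigma=[m]^{-1}(O(\zeta))$$
consists of more than $M[K:\Q]$ Galois orbits. This $m_0$ does not depend on $S$.

Fix $m\ge m_0$ and $S$. Suppose that a torsion point $\zeta$ of order $N$ is $S$-integral with respect to $[m](Y)$, and that $\delta(\zeta)$ is large in terms of $A,Y,m$ and $S$. Put $\mathfrak n=[K(\zeta):K]$. Every $\xi\in\Sigma$ is $S$-integral with respect to $Y$ and satisfies $\delta(\xi)\ge\delta(\zeta)$. Its order lies between $N$ and $mN$, and its degree over $K$ is at least $\mathfrak n$. By Lemma \ref{lem:spike} every orbit in $\Sigma$ meets one of the $[K:\Q]$ sets
$$\Sigma_\sigma=\{\xi\in\Sigma:\lambda_{Y,\sigma}(\xi)>\mathfrak n\,(mN)^{-\epsilon/2}\}.$$

Let $\xi_1,\xi_2\in\Sigma_\sigma$. Both $m\xi_1$ and $m\xi_2$ generate $K(\zeta)$, so $[K(\xi_1,\xi_2):K]\le m^{4g}\mathfrak n$. The pair has order $N'\ge N$. Since $N$ is large in terms of $m$, we get
$$\lambda_{Y,\sigma}(\xi_i)>\mathfrak n\,(mN)^{-\epsilon/2}\ge m^{4g}\mathfrak nN^{-\epsilon}\ge[K(\xi_1,\xi_2):K]\,N'^{-\epsilon}\qquad\text{for }i=1,2.$$
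By Theorem \ref{thm:repulsion} there are at most $M$ possibilities for $\xi_2$ once $\xi_1$ is given. So $\#\Sigma_\sigma\le M$, and $\Sigma$ consists of at most $M[K:\Q]$ orbits. This contradicts the choice of $m_0$.

Hence $\delta$ is bounded on the torsion points that are $S$-integral with respect to $[m](Y)$. They lie in finitely many proper algebraic subgroups of $A$ and are not Zariski dense.
\end{proof}

\end{document}
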